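\documentclass[10pt, a4paper, reqno, oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
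\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\inv}{inv}

\title{On Heegner points and torsion zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

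\begin{document}

\begin{abstract}
We show that every finite abelian group embeds in the Chow group of zero-cycles of a K3 surface over $\Q$, and in the Albanese kernel of an abelian surface over $\Q$. In particular, the theorems of Mazur and Merel have no analogue for zero-cycles on these surfaces. The cycles are built from Heegner points on a product of two elliptic curves and are detected by Kolyvagin's descent. With the same descent we prove, under a large image hypothesis, the everywhere locally trivial part of an integral Tate conjecture for one-cycles on the arithmetic threefold attached to such a product.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Mazur \cite{mazur} and Merel \cite{merel}, only finitely many groups occur as the torsion subgroup of an elliptic curve over a given number field. For a surface $X$, the role of the group of points is played by the Chow group $\CH_0(X)$, whose new part is the kernel $T(X)$ of the Albanese map on cycles of degree zero. Over a number field, the conjectures of Bass, Beilinson and Bloch predict that $T(X)$ is finite. It is then natural to ask how large its torsion can be when $X$ runs over the K3 surfaces or the abelian surfaces over $\Q$. For the Brauer groups of K3 surfaces, a uniform bound has been conjectured by V\'arilly-Alvarado \cite{varilly}.

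Much of what is known concerns products of elliptic curves and goes in the direction of upper bounds. Mildenhall \cite{mildenhall}, Flach \cite{flach} and Langer--Saito \cite{langer-saito} proved finiteness theorems for self-products, and Gazaki--Love \cite{gazaki-love:torsion} found families in which the cycles coming from rational points are torsion. Over a local field, the Albanese kernel of a product of two Tate curves can have large finite quotients, as shown by Yamazaki \cite{yamazaki}. The local-global conjecture of Colliot-Th\'el\`ene \cite{ct} predicts that these quotients are reached by global cycles, up to the Brauer--Manin obstruction. Global cycles with prescribed local behaviour have been found in examples by Gazaki--Koutsianas \cite{gazaki} and Wills \cite{wills}; see \cite{gazaki-love:kummer} for Kummer surfaces. However, we know of no earlier construction of torsion cycles of arbitrarily large prime order on K3 surfaces over a fixed number field. Our first result answers the question.

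\begin{theoremx}[Corollary \ref{cor:groups}]\label{thm:A}
Let $F$ be a number field and let $\Gamma$ be a finite abelian group. There are elliptic curves $E_1,E_2$ over $\Q$ such that, writing $A=E_1\times E_2$ and $X$ for the Kummer surface of $A$, the group $\Gamma$ embeds both in $T(A_F)$ and in $\CH_0(X_F)$.
\end{theoremx}

This comes from a statement about a single surface $A=E_1\times E_2$. Let $p$ be any prime, $p=2$ included, and let $a\ge1$. Let $\Sigma$ be a non-empty set of primes $r\equiv1\bmod p^a$, of even cardinality, at which both curves have split multiplicative reduction and Tate parameters that are $p^a$-th powers. The Hilbert symbols at these primes define a homomorphism $s_\Sigma\colon T(A)\to(\Z/p^a)^\Sigma$ (see Section \ref{sec:symbols}).

\begin{theoremx}[Theorem \ref{thm:symbols}]\label{thm:B}
Suppose that $E_1$ and $E_2$ are not isogenous over $\Qbar$, and that $E_1[p]$ and $E_2[p]$ are absolutely irreducible and non-isomorphic. Then the restriction of $s_\Sigma$ to the torsion subgroup of $T(A)$ has cyclic cokernel.
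\end{theoremx}

The cycles that we use are traces of products of two Heegner points. In Section \ref{sec:heegner} we prove that they are torsion. They are Fourier coefficients of a Siegel modular form of genus two, by the modularity of Kudla's generating series \cite{yzz:gkz}, \cite{bruinier-raum}, and this form vanishes because its local components cannot come from a global quadratic space. An obstruction of a similar nature was used by Qiu and Zhang \cite{qiu-zhang} to kill modified diagonal cycles.

The harder task is to show that the cycles are non-zero, since Heegner points may be highly divisible by $p$. In Section \ref{sec:descent} we pass to the saturation of the module of Heegner points in a long cyclic $p$-extension ramified at Kolyvagin primes. For a suitable choice of primes this module is cyclic, and a higher derivative of its generator spans a Selmer group of dimension one. We then move that Selmer group by adding one more prime. The argument rests on Kolyvagin's descent \cite{kolyvagin}, twisted by a ring class character as in Bertolini--Darmon \cite{bertolini-darmon} and written with the Selmer structures of Mazur--Rubin \cite{mazur-rubin}. Higher derivatives of Heegner points go back to Darmon \cite{darmon}, and the use of a large module of Heegner points to fill out a ramified Selmer group is due to \c{C}iperiani--Wiles \cite{ciperiani-wiles}. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:torsion}.

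In Section \ref{sec:one-cycles} we apply the same descent to the abelian scheme $\calA$ extending $A$ over $\Z[1/S]$, where $S$ is a finite set of primes containing $p$ and the primes of bad reduction. Let $\T=T_pE_1\otimes T_pE_2$. The group $H^2(\Z[1/S],\T)$ is a direct summand of $H^4(\calA,\Zp(2))$, and we denote by $\sha^2(\T)$ the subgroup of classes that are locally trivial at $S$. Over finite fields, the strong integral Tate conjecture for one-cycles predicts that the analogous classes are algebraic; see \cite{ct}, and \cite{scavia-suzuki}, \cite{tian-xu} for recent progress. We prove this over $\Z[1/S]$.

\begin{theoremx}[Theorem \ref{thm:tate}]\label{thm:C}
Suppose that $p$ is odd and that the image of $G_\Q$ in $\Aut(T_pE_1)\times\Aut(T_pE_2)$ contains $\SL_2(\Zp)\times\SL_2(\Zp)$. Then every element of $\sha^2(\T)$ is the class of an element of $\CH_1(\calA)\otimes\Zp$.
\end{theoremx}

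The hypothesis holds for almost all $p$ if the two curves have no complex multiplication and are not isogenous over $\Qbar$. None of the three theorems assumes anything about ranks or Shafarevich--Tate groups of elliptic curves. The automorphic vanishing statement used in Section \ref{sec:heegner} is proved in Appendix \ref{app:theta}.

\subsection{Notation}

We fix embeddings of $\Qbar$ in $\C$ and in $\Qbar_p$, and write $\tau\in G_\Q$ for complex conjugation. We denote by $\Af$ the finite ad\`eles of $\Q$. For an imaginary quadratic field $K$, the ring class field of conductor $c$ is $K[c]$.

Let $A=E_1\times E_2$ be a product of elliptic curves over $\Q$. For a field $F\supseteq\Q$ and points $P_i\in E_i(F)$, set
\[
\{P_1,P_2\}:=[(P_1,P_2)]-[(P_1,0)]-[(0,P_2)]+[(0,0)]\in T(A_F).
\]
This is the exterior product of the divisor classes $[P_i]-[0]$, so it is additive in each variable. If $F$ is a number field, we write $\{P_1,P_2\}_{F/\Q}\in T(A)$ for its push-forward. The index $i$ always runs over $\{1,2\}$.

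\section{Heegner points and zero-cycles}\label{sec:heegner}

In this section we introduce the groups of Heegner points that are used throughout, and we prove that the zero-cycles built from them have finite order.

\subsection{The setting}\label{sec:setting}

Let $E_1,E_2$ be elliptic curves over $\Q$ and let $p$ be a prime. Let $S$ be a finite set of primes containing $p$ and the primes of bad reduction of both curves. Let $\Sigma\subseteq S$ be a set of even cardinality, possibly empty, of primes at which both curves have multiplicative reduction.

\begin{assumption}\label{ass:curves}
The curves $E_1$ and $E_2$ have no complex multiplication and are not isogenous over $\Qbar$.
\end{assumption}

Fix an imaginary quadratic field $K$ of discriminant $D_K<-4$ in which the primes of $\Sigma$ are inert and those of $S\smallsetminus\Sigma$ are split. Since $K$ ramifies at a prime outside $S$, the groups $G_K$ and $G_\Q$ have the same image in $\Aut(T_pE_1)\times\Aut(T_pE_2)$.

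Let $B$ be the indefinite quaternion algebra over $\Q$ ramified exactly at $\Sigma$. For a compact open subgroup $U\subseteq B^\times(\Af)$, let $X_U/\Q$ be the Shimura curve whose complex points are
\[
B^\times\backslash(\C\smallsetminus\R)\times B^\times(\Af)/U,
\]
together with the cusps if $\Sigma$ is empty. Complex conjugation acts by $[z,h]\mapsto[\bar z,h]$ (see \cite{milne-shih}). Following \cite[Section 3.2]{yzz:book}, let $\pi_i$ be the direct limit over $U$ of the groups of morphisms $X_U\to E_i$ that send the Hodge class of every geometric component to a torsion point, tensored with $\Q$. It is the representation of $B^\times(\Af)$ attached to $E_i$ by modularity and the Jacquet--Langlands correspondence. In particular, the centre acts trivially on it, and at a good prime $\ell$ the Hecke operator $T_\ell$ acts on spherical vectors as $a_\ell(E_i)$.

\subsection{Heegner points}

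Fix an embedding $K\subseteq B$ and a fixed point $z_0\in\C\smallsetminus\R$ of $K^\times$, and let $x=[z_0,1]$. By Shimura's reciprocity law, the image of $x$ in each $X_U$ is defined over $K^{\mathrm{ab}}$, and its conjugates over $K$ are the points $[z_0,t]$ with $t\in\Ad_{K,f}^\times$.

\begin{definition}
For a finite abelian extension $F/K$, let $\calH_i(F)$ be the group of points $P\in E_i(F)$ whose image in $E_i(K^{\mathrm{ab}})\otimes\Q$ equals $f(x)$ for some $f\in\pi_i$.
\end{definition}

The group $\calH_i(F)$ is stable under $\Gal(F/K)$, and $E_i(F)/\calH_i(F)$ is torsion-free. We need the following non-vanishing theorem.

\begin{theorem}[Cornut--Vatsal]\label{thm:cv}
Let $\ell_0\notin S$ be a prime not dividing $D_K$. Let $\eta$ be a character of finite and sufficiently large order of the Galois group of the anticyclotomic $\Z_{\ell_0}$-extension of $K$, and let $H$ be the field that it cuts out. Then $\eta$ occurs in $\calH_i(H)\otimes\Qbar$.
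\end{theorem}

\begin{proof}
Since $\Sigma$ has even cardinality, \cite[Theorem 1.5]{cornut-vatsal} gives, for every large power of $\ell_0$, a character $\eta$ of that order with $L'(E_i/K,\eta,1)\ne0$. The local root numbers select the algebra $B$, so $\eta$ occurs in $\calH_i(H)\otimes\Qbar$ by the Gross--Zagier formula \cite[Theorem 1.2]{yzz:book}. The same then holds for the Galois conjugates of $\eta$, which are all the characters of that order.
\end{proof}

The main result of this section is the following.

\begin{theorem}\label{thm:torsion}
Let $F/K$ be a finite abelian extension and let $P_i\in\calH_i(F)$. Then $\{P_1,P_2\}_{F/\Q}$ has finite order in $T(A)$.
\end{theorem}

\subsection{Special cycles}\label{sec:special}

Let $V$ be the quadratic space $(B,\Nrd)$, of signature $(2,2)$. Its spin similitude group is
\[
\G=\{(h_1,h_2)\in B^\times\times B^\times:\Nrd h_1=\Nrd h_2\},
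\]
acting by $y\mapsto h_1yh_2^{-1}$. The space $\mathcal D$ of oriented negative planes in $V_\R$ is identified with the set of pairs $(z_1,z_2)$ of non-real numbers lying in the same half-plane. For a neat compact open subgroup $U\subseteq\G(\Af)$, let
\[
\mathcal M_U=\G(\Q)\backslash\mathcal D\times\G(\Af)/U,
\]
seen as a surface over $\C$. It has a finite morphism to a product of two open Shimura curves.

To a $U$-invariant Schwartz function $\varphi$ on $V(\Af)^2$ and a positive semi-definite $2\times2$ rational matrix $Q$, Kudla \cite{kudla} attaches a class $Z_U(Q,\varphi)\in\CH_0(\mathcal M_U)\otimes\C$. If $Q$ is positive definite, then
\begin{equation}\label{eq:special}
Z_U(Q,\varphi)=\sum_{(y,z,h)}\varphi(h^{-1}y)\,[z,h].
\end{equation}
Here the sum runs over the $\G(\Q)$-orbits of triples in which $y\in V^2$ has Gram matrix $Q$, the plane $z\in\mathcal D$ is orthogonal to $y$, and $h\in\G(\Af)/U$. These classes are compatible with pull-back in $U$ and with the action of $\G(\Af)$ \cite[Section 5]{kudla}.

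\begin{theorem}[Yuan--Zhang--Zhang \cite{yzz:gkz}, Bruinier--Westerholt-Raum \cite{bruinier-raum}]\label{thm:modularity}
For every linear form $\Psi$ on $\CH_0(\mathcal M_U)\otimes\C$, the series $\sum_Q\Psi(Z_U(Q,\varphi))\,q^Q$ is a holomorphic Siegel modular form of genus $2$ and weight $2$. Its dependence on $\varphi$ is equivariant for the Weil representation of $\Sp_4(\Af)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Choose $f_i\in\pi_i$ with $f_i(x)=P_i\otimes1$. The map $T(A)\otimes\Q\to T(A_\C)\otimes\Q$ is injective \cite[Appendix to Lecture 1]{bloch}. It is therefore enough to show that our cycle is killed by every homomorphism $\psi\colon T(A_\C)\to\Q$. For two complex points $x_1,x_2$ of the tower of Shimura curves, set
\[
\Psi(x_1,x_2):=\psi\bigl(\{f_1(x_1),f_2(x_2)\}\bigr).
\]
This function respects rational equivalence on the product of two complete Shimura curves. It vanishes if $x_1$ or $x_2$ is a cusp, by the Manin--Drinfeld theorem. Hence it defines a linear form on $\CH_0(\mathcal M_U)\otimes\C$ for every small enough $U$. The series
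\[
\Theta_\varphi:=\mathrm{vol}(U)\sum_Q\Psi\bigl(Z_U(Q,\varphi)\bigr)q^Q
\]
does not depend on $U$, and by Theorem \ref{thm:modularity} the map $\varphi\mapsto\Theta_\varphi$ is an $\Sp_4(\Af)$-equivariant map to Siegel modular forms of weight $2$.

We compute the Hecke eigenvalues of $\Theta_\varphi$. For $\ell\notin S$, write $a_\ell(E_i)=\sqrt\ell\,(\alpha_{i,\ell}+\alpha_{i,\ell}^{-1})$. For almost all $\ell$, the biadditivity of the symbol shows that $\Psi$ is an eigenfunction of the spherical Hecke algebra of $\mathrm{PGL}_2(\Q_\ell)$ in each variable. It is thus an eigenfunction of the spherical Hecke algebra of $\mathrm{SO}(V)(\Q_\ell)=\G(\Q_\ell)/\Q_\ell^\times$, with Satake parameter $\{\alpha_{1,\ell}^{\pm1}\alpha_{2,\ell}^{\pm1}\}$. On the unramified Schwartz function, the Hecke algebra of $\Sp_4(\Q_\ell)$ acts through that of the orthogonal group, by the homomorphism dual to $\mathrm{SO}_4\subseteq\mathrm{SO}_5$ \cite{rallis}. So $\Theta_\varphi$ is an eigenvector at almost all $\ell$, with parameter
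\begin{equation}\label{eq:satake}
\bigl\{1,\ (\alpha_{1,\ell}\alpha_{2,\ell})^{\pm1},\ (\alpha_{1,\ell}/\alpha_{2,\ell})^{\pm1}\bigr\}.
\end{equation}
By Proposition \ref{prop:theta}, we conclude that $\Theta_\varphi=0$ for every $\varphi$.

Now let $y_0\in V^2$ be a basis of $K\subseteq B$, and let $Q$ be its Gram matrix. The stabilizer of $y_0$ in $\G$ is $K^\times$, embedded diagonally, and the points of $\mathcal D$ orthogonal to $y_0$ are $(z_0,z_0)$ and $(\bar z_0,\bar z_0)$. By Witt's theorem, $\G(\Q)$ acts transitively on the pairs with Gram matrix $Q$. Moreover, $Uy_0$ is compact and open in the set of adelic pairs with Gram matrix $Q$. Choose $\varphi$ whose restriction to this set is the characteristic function of $Uy_0$. By \eqref{eq:special}, the vanishing of the $Q$-th coefficient of $\Theta_\varphi$ reads
\[
\sum_{t\in K^\times\backslash\Ad_{K,f}^\times/(U\cap\Ad_{K,f}^\times)}\Bigl(\Psi\bigl([z_0,t],[z_0,t]\bigr)+\Psi\bigl([\bar z_0,t],[\bar z_0,t]\bigr)\Bigr)=0.
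\]
For $U$ small, the left-hand side is a positive multiple of $\sum_\rho\psi(\{\rho P_1,\rho P_2\})$, where $\rho$ runs over the embeddings of $F$ in $\C$. This last sum is the value of $\psi$ on $\{P_1,P_2\}_{F/\Q}$.
\end{proof}

\section{Kolyvagin's descent}\label{sec:descent}

In this section we show that certain Selmer groups of $E_1$ and $E_2$ are simultaneously generated by derivatives of Heegner points. We keep the notation and the assumption of Section \ref{sec:setting}, and we fix $n=p^b$ with $b\ge2$.

\subsection{Hypotheses}\label{sec:hypotheses}

\begin{assumption}\label{ass:residual}
The $G_\Q$-modules $E_1[p]$ and $E_2[p]$ are absolutely irreducible and non-isomorphic.
\end{assumption}

The same is then true over $K$, and in particular $E_i(K^{\mathrm{ab}})[p]=0$. In Section \ref{sec:one-cycles} we will need a stronger condition, which is assumed only where we say so.

\begin{assumption}\label{ass:image}
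The prime $p$ is odd and the image of $G_\Q$ in $\Aut(T_pE_1)\times\Aut(T_pE_2)$ contains $\SL_2(\Zp)\times\SL_2(\Zp)$.
\end{assumption}

Choose a prime $\ell_0\notin S$, dividing neither $D_K$ nor the class number of $K$, such that $\ell_0\equiv3\bmod4$ and $p$ is a square modulo $\ell_0$. Then $p$ has odd order modulo every power of $\ell_0$. Fix a non-trivial character $\eta$ for which Theorem \ref{thm:cv} holds for both curves, let $H$ be the field that it cuts out, and set $\Delta=\Gal(H/K)$. The extension $H/K$ is totally ramified at a prime above $\ell_0$, so it is linearly disjoint from every extension of $K$ unramified outside $S$.

Let $\calO=\Zp[\eta]$, which is unramified over $\Zp$, and let $\F=\calO/p$. Set $\eta_1=\eta$ and $\eta_2=\eta^{-1}$, and
\[
M_i=E_i[p]\otimes\F(\eta_i^{-1}),\qquad M_i^*=E_i[p]\otimes\F(\eta_i).
\]
These two modules are in duality under the Weil pairing. Restriction identifies $H^1(K,M_i)$ with the $\eta_i$-eigenspace of $H^1(H,E_i[p])\otimes\F$, and conjugation by $\tau$ gives an $\F$-linear isomorphism $H^1(K,M_i)\cong H^1(K,M_i^*)$.

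\begin{lemma}\label{lem:modules}
The ring $\F_p[G_K]$ surjects onto the ring of $\F$-linear endomorphisms of each of $M_1$, $M_1^*$, $M_2$, $M_2^*$. These four $\F_p[G_K]$-modules are simple and pairwise non-isomorphic.
\end{lemma}

\begin{proof}
By linear disjointness, $\F_p[G_K]$ acts through $\End(E_i[p])\otimes\F$, which gives the first claim and simplicity. The restriction to $G_H$ distinguishes $i=1$ from $i=2$. Finally, $M_i\not\cong M_i^*$ because $\eta^{-1}$ is not of the form $\eta^{p^j}$.
\end{proof}

If $F$ is abelian over $K$ and is a finite $p$-extension of $H$, we identify $\Delta$ with the prime-to-$p$ part of $\Gal(F/K)$. We write $\Lambda_i(F)$ for the $\eta_i$-eigenspace of $\calH_i(F)\otimes\calO$. It is a free $\calO$-module, saturated in $E_i(F)\otimes\calO$.

By Theorem \ref{thm:cv} we can fix a level $U\supseteq\hat\Z^\times$, morphisms $f_i\colon X_U\to E_i$ defining elements of $\pi_i$, and an integer $c$ with the following properties. The field $K[c]$ contains $H$, the image of $x$ lies in $X_U(K[c])$, and the $\eta_i$-component $y_i\in\Lambda_i(H)$ of $\Tr_{K[c]/H}f_i(x)$ is non-zero. Fix $e_0\ge1$ such that $y_i\notin p^{e_0}\Lambda_i(H)$ for both $i$.

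\subsection{Kolyvagin primes}\label{sec:primes}

We need primes $\ell$ for which $\ell+1$ is very divisible by $p$ while $a_\ell(E_i)$ has bounded valuation. We obtain them by moving the Frobenius class slightly away from $\tau$. A device of this kind, with a scalar in place of our element $\gamma$, is used by Nekov\'a\v{r} \cite{nekovar} and by Mastella--Zerman \cite[Section 2.8]{mastella-zerman}.

By Assumption \ref{ass:curves} and the theorems of Serre \cite{serre} and Faltings, the image of $G_K$ in $\Aut(T_pE_1)\times\Aut(T_pE_2)$ contains an open subgroup of $\SL_2(\Zp)\times\SL_2(\Zp)$. The same is then true for the second closed commutator subgroup of $G_K$. An open subgroup of $\SL_2(\Zp)$ spans the algebra of all matrices. Hence the second commutator subgroup contains an element $\gamma$ that acts trivially on $E_1[n^2]$ and $E_2[n^2]$ and is such that
\[
g:=\tau\gamma
\]
has non-zero trace on both Tate modules. Let $e_1$ be the larger of the valuations of these two traces.

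Let $\Sel_i(1)\subseteq H^1(K,M_i)$ be the $\eta_i$-eigenspace of $\Sel_p(E_i/H)\otimes\F$. It contains $\Lambda_i(H)/p$, so it is non-zero. Set
\[
t=1+\max_i\dim_\F\Sel_i(1),\qquad C=e_0+te_1,\qquad N=2Cb+e_1.
\]
Let $R$ be the field obtained from $K(\mu_{p^N})$ by adjoining the $p^N$-th roots of all elements of $K^\times$ whose valuations outside $S$ are divisible by $p^N$. It is finite and Galois over $\Q$, and it is metabelian and unramified outside $S$ over $K$. Put
\[
\Omega_0=R(E_1[p^N],E_2[p^N]),\qquad\Omega=\Omega_0H.
\]

\begin{definition}
A \emph{Kolyvagin prime} is a prime $\ell\notin S$, not dividing $cD_K$, such that the Frobenius class of $\ell$ in $\Gal(\Omega/\Q)$ contains $g$, and $U$ contains a maximal compact subgroup of $B^\times(\Q_\ell)$ that contains $(\calO_K\otimes\Z_\ell)^\times$. We denote by $\calN$ the set of products of at most $t$ distinct Kolyvagin primes.
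\end{definition}

The condition on $U$ excludes only finitely many primes. The element $\gamma$ acts trivially on $RH$. Therefore a Kolyvagin prime $\ell$ is inert in $K$, and the prime $\lambda=(\ell)$ of $K$ splits completely in $RH(E_1[n^2],E_2[n^2])$. Moreover, $p^N$ divides $\ell+1$, and $a_\ell(E_i)$ has valuation at most $e_1$.

\begin{lemma}\label{lem:character}
For every Kolyvagin prime $\ell$ there is a homomorphism $\chi_\ell\colon\Gal(K[\ell]/K)\to\Z/p^N$ that is surjective on the inertia group at $\lambda$ and trivial on the decomposition groups above $S$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the quotient of $\Ad_K^\times$ by $K^\times\Ad_\Q^\times$, by the $p^N$-th powers, by the groups $K_w^\times$ for $w$ above $S\cup\{\infty\}$, and by the local units away from $\lambda$. The group $\calO_\lambda^\times/\Z_\ell^\times(\calO_\lambda^\times)^{p^N}$ is cyclic of order $p^N$, and we claim that it injects in $\mathcal C$.

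Suppose that $u\in\calO_\lambda^\times$ has trivial image. Since $\Ad_\Q^\times=\Q^\times\R_{>0}\hat\Z^\times$, there is $\alpha\in K^\times$, with valuations divisible by $p^N$ outside $S$, such that $u\in\alpha\Z_\ell^\times(K_\lambda^\times)^{p^N}$. As $\lambda$ splits in $R$, the element $\alpha$ is a $p^N$-th power in $K_\lambda$, and the claim follows. Since $\mathcal C$ is killed by $p^N$, an isomorphism from our cyclic group to $\Z/p^N$ extends to $\mathcal C$. We conclude by class field theory.
\end{proof}

Let $W=\Hom(E_1[p]\otimes E_2[p],\mu_p)$, and let $W^+$ be the subspace fixed by $\tau$.

\begin{lemma}\label{lem:chebotarev}
Let $\mathcal S_i\subseteq H^1(K,M_i^*)$ be finite-dimensional subspaces and let $\phi_i\colon\mathcal S_i\to M_i^*$ be $\F$-linear maps.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There are infinitely many Kolyvagin primes $\ell$ at which the classes of $\mathcal S_1$ and $\mathcal S_2$ are unramified and such that, for a suitable Frobenius element $\Fr_\lambda\in G_K$, one has $s(\Fr_\lambda)=\phi_i(s)$ for both $i$ and all $s\in\mathcal S_i$.
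\item Under Assumption \ref{ass:image}, let $v\in H^1(\Q,W)$ be non-zero and let $u\in W^+$. Then one can require in addition that $v$ is unramified at $\ell$ and $v(\Fr_\lambda)=u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The subgroup $\Gal(\Omega/\Omega_0)\cong\Delta$ is central in $\Gal(\Omega/K)$ and acts on $M_i^*$ by a non-trivial character. Hence $H^1(\Omega/K,M_i^*)=0$, and $\mathcal S_i$ injects in $\Hom(G_\Omega,M_i^*)$. The image of the evaluation map $G_\Omega\to\Hom_\F(\mathcal S_i,M_i^*)$ is a $G_K$-submodule. By Lemma \ref{lem:modules} it is the annihilator of a subspace of $\mathcal S_i$, and this subspace is zero by injectivity. So the evaluation map is surjective.

The map $h\mapsto(s\mapsto s(ghg^{-1}))$ is then surjective too. It is $G_K$-equivariant if the action on $M_i^*$ is conjugated by $g$, which turns this module into a copy of $M_i$. We have obtained four surjections from $G_\Omega$ onto isotypic modules of distinct types, so their product is surjective.

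Represent the classes by cocycles, depending linearly on the class. The element $g^2$ acts trivially on $M_i^*$, so for $h\in G_\Omega$ we have
\[
s\bigl((gh)^2\bigr)=s(ghg^{-1})+s(g^2)+s(h).
\]
We can therefore choose $h$ such that $s((gh)^2)=\phi_i(s)$ for all $s$. By Chebotarev's theorem, infinitely many primes have Frobenius $gh$ in a finite Galois extension of $\Q$ that contains $\Omega$ and splits all our cocycles. These primes have the required property.

(ii) The module $W$ is a simple $G_K$-module of dimension $4$. Let $\Omega_1=K(E_1[p^N],E_2[p^N])$. The central element $(-1,1)$ of $\Gal(\Omega_1/\Q)$ acts on $W$ as $-1$, so $v$ restricts to a surjection $G_{\Omega_1}\to W$. The group $\Gal(\Omega/\Omega_1)$ is abelian, and its simple $G_K$-subquotients are cyclic. Hence $v$ is still surjective on $G_\Omega$. Since $\Gal(\Omega/\Omega_0)$ acts trivially on $W$, this module is of a fifth type, and $v(h)$ can be prescribed together with the values in (i). It remains to note that $v((gh)^2)=(1+\tau)(v(g)+v(h))$ and that $(1+\tau)W=W^+$.
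\end{proof}

\subsection{Selmer structures}

Let $\ell$ be a Kolyvagin prime. The group $G_{K_\lambda}$ acts trivially on $M_i$, so $H^1(K_\lambda,M_i)=\Hom(K_\lambda^\times,M_i)$. This is the direct sum of the unramified subspace and the \emph{transverse} subspace $\Hom(K_\lambda^\times/\Q_\ell^\times,M_i)$, both of dimension $2$. The same holds for $M_i^*$. The two transverse subspaces are orthogonal complements under local duality. Indeed, the cup product of a character of order $p$ of $K_\lambda^\times/\Q_\ell^\times$ with itself is zero; for $p=2$ this is because the character lifts to $\Z/4$.

\begin{definition}
For $m\in\calN$, let $\Sel_i(m)\subseteq H^1(K,M_i)$ be the group of classes that are transverse at the primes dividing $m$ and whose restriction to $H$ lies in the local Kummer image, tensored with $\F$, at all other places. Define $\Sel_i^*(m)\subseteq H^1(K,M_i^*)$ in the same way.
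\end{definition}

Since $[H:K]$ is prime to $p$, these two Selmer structures are dual to each other. Conjugation by $\tau$ interchanges $\Sel_i(m)$ and $\Sel_i^*(m)$, and fixes every Kolyvagin prime $\lambda$. Thus $\loc_\lambda$ has the same rank on the two groups.

\begin{lemma}\label{lem:step}
Let $m\ell\in\calN$ with $\ell$ prime.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $\loc_\lambda$ has rank $2$ on $\Sel_i^*(m)$, then $\dim\Sel_i(m\ell)=\dim\Sel_i(m)-2$.
\item Suppose that $\Sel_i(m)$ is a line and that $\loc_\lambda$ is non-zero on $\Sel_i^*(m)$. Then relaxing the condition at $\lambda$ in $\Sel_i(m)$ gives a group of dimension $2$. Moreover, $\dim\Sel_i(m\ell)\le1$, and every non-zero class of $\Sel_i(m\ell)$ is ramified at $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By global duality \cite[Theorem 2.3.4]{mazur-rubin}, relaxing the condition at $\lambda$ increases the dimension by $2-\dim\loc_\lambda\Sel_i^*(m)$. In case (i) nothing is gained, so $\Sel_i(m\ell)$ is the kernel of $\loc_\lambda$ on $\Sel_i(m)$. In case (ii) the relaxed group is a plane. Its classes that are unramified at $\lambda$ form the line $\Sel_i(m)$, and this line meets $\Sel_i(m\ell)$ trivially because $\loc_\lambda$ is injective on it.
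\end{proof}

\subsection{Derivative classes}\label{sec:derivative}

Let $m\in\calN$ with $m>1$. For $0\le j\le N$, let $L_j$ be the compositum of $H$ and of the field cut out by $\sum_{\ell\mid m}\chi_\ell$ modulo $p^j$. The extension $L_j/H$ is cyclic of degree $p^j$. It is totally ramified above $m$, unramified elsewhere, and split above $S$. Fix a generator $\sigma$ of $\Gal(L_N/H)$.

\begin{lemma}\label{lem:rank}
There is $j$, with $b\le j\le N$, such that for both $i$ the kernel of $\Tr_{L_j/L_{j-b}}$ on $\Lambda_i(L_j)$ has rank at least $p^j-p^{j-b}$.
\end{lemma}

\begin{proof}
Translating $x$ to an adjacent vertex of the Bruhat--Tits tree at each $\ell\mid m$ gives a point $x_m\in X_U(K[cm])$. The $\ell+1$ adjacent vertices are permuted simply transitively by $(\calO_K/\ell)^\times/\F_\ell^\times$. This gives the usual norm relation
\[
\Tr_{K[cm]/K[c]}f_i(x_m)=\prod_{\ell\mid m}a_\ell(E_i)\cdot f_i(x)
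\]
modulo torsion. Let $z_i\in\Lambda_i(L_N)$ be the $\eta_i$-component of $\Tr_{K[cm]/L_N}f_i(x_m)$. Then
\begin{equation}\label{eq:trace}
\Tr_{L_N/H}z_i=\prod_{\ell\mid m}a_\ell(E_i)\cdot y_i\notin p^C\Lambda_i(H).
\end{equation}

For $1\le j\le N$, let $\Phi_j$ be the $p^j$-th cyclotomic polynomial, which is irreducible over $\calO$. Let $J_i$ be the set of those $j$ for which $\Phi_j$ does not divide the characteristic polynomial of $\sigma$ on $\Lambda_i(L_N)$. The element $z_i'=\prod_{j\notin J_i}\Phi_j(\sigma)z_i$ is fixed by $\sigma$, so it lies in $\Lambda_i(H)$, and
\[
\Tr_{L_N/H}z_i=\prod_{j\in J_i}\Phi_j(\sigma)z_i'=p^{|J_i|}z_i'.
\]
By \eqref{eq:trace} we get $|J_i|<C$. Since $N\ge2Cb$, there are $b$ consecutive integers $j-b+1,\dots,j$ in $[1,N]$ that avoid $J_1\cup J_2$. The corresponding isotypic components are defined over $L_j$ and killed by $\Tr_{L_j/L_{j-b}}$, and their ranks add up to at least $p^j-p^{j-b}$.
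\end{proof}

For each $m$, fix such an integer $j$ and write
\[
L=L_j,\qquad L'=L_{j-b},\qquad\calG=\Gal(L/H),\qquad d=p^j,\qquad e=d-d/n.
\]
Thus $L/L'$ is cyclic of degree $n$. Let $\Lambda_i^\circ$ be the kernel of $\Tr_{L/L'}$ on $\Lambda_i(L)$. A bar will denote the reduction of a point at a given prime $w$ above $m$, and we identify $E_i[n]$ with its reduction.

\begin{lemma}\label{lem:reduction}
Let $P\in E_i(L)$ have trace zero to $L'$, and let $w$ be a prime of $L$ above $m$. Then $\bar P\in E_i[n]$ and $P\in nE_i(L_w)$.
\end{lemma}

\begin{proof}
Since $w$ is totally ramified over $L'$, the trace of $P$ reduces to $n\bar P$, which is therefore zero. The group $E_i[n^2]$ is rational over the residue field, so $\bar P$ is divisible by $n$ there. We conclude by Hensel's lemma.
\end{proof}

\begin{proposition}\label{prop:derivative}
Let $m\in\calN$ with $m>1$. Then $\Sel_i(m)\ne0$. If $\Sel_i(m)$ is a line, with generator $\kappa_i$, there is $P_i\in\Lambda_i^\circ$ with the following properties:
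\begin{enumerate}[label=\emph{(\roman*)}]
\item $(\sigma-1)^eP_i\in p\Lambda_i^\circ$;
\item the restriction of $\kappa_i$ to $L$ is the Kummer class of $(\sigma-1)^{e-1}P_i$;
\item if $\iota\in G_H$ lifts $\sigma$ and lies in the inertia group at a prime above $m$, then $\kappa_i(\iota)=(n/p)\bar P_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The module $\Lambda_i^\circ$ is saturated in $E_i(L)\otimes\calO$. So the Kummer map embeds $\mathcal V=\Lambda_i^\circ/p$ in the $\eta_i$-eigenspace of $H^1(L,E_i[p])\otimes\F$. Since $E_i(L)[p]=0$, inflation-restriction identifies $\mathcal V^\calG$ with a subspace of $H^1(K,M_i)$.

We check that $\mathcal V^\calG\subseteq\Sel_i(m)$. Above $S$ the extension $L/H$ is split, so the Kummer condition holds. At the primes outside $S$ and $m$ it is unramified, and the Kummer condition is the unramified one, so again it holds. At $\lambda\mid m$, Lemma \ref{lem:reduction} shows that our classes become trivial over $L_w$. They therefore factor through $\Gal(L_w/K_\lambda)$, which is a quotient of $K_\lambda^\times/\Q_\ell^\times$, and so they are transverse. By Lemma \ref{lem:rank} we have $\mathcal V\ne0$, and since $\calG$ is a $p$-group we get $\Sel_i(m)\ne0$.

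Suppose now that $\Sel_i(m)$ is a line. Then $\mathcal V^\calG=\Sel_i(m)$, so $\sigma$ has a single Jordan block on $\mathcal V$. The operator $\Tr_{L/L'}$ is given by a polynomial in $\sigma$ that is congruent to $(\sigma-1)^e$ modulo $p$. Thus
\begin{equation}\label{eq:polynomial}
(\sigma-1)^e=\Tr_{L/L'}+p\,\xi(\sigma),\qquad\xi\in\Z[X],\qquad\xi(1)=-n/p.
\end{equation}
Hence $(\sigma-1)^e$ kills $\mathcal V$, and by Lemma \ref{lem:rank} the block has size exactly $e$. This gives an element $P_i$ satisfying (i) and (ii).

For (iii), recall that if $Q\in E_i(L)$ is fixed by $\calG$ modulo $p$, the class over $H$ that restricts to its Kummer class is represented by
\[
h\longmapsto(h-1)Q'-\tfrac1p(h-1)Q.
\]
Here $Q'\in E_i(\Qbar)$ satisfies $pQ'=Q$, and the division takes place in $E_i(L)$. For $h=\iota$ the first term reduces to zero. By linearity we may apply this to $Q=(\sigma-1)^{e-1}P_i$. By \eqref{eq:polynomial}, the value $\kappa_i(\iota)$ is the reduction of $-\xi(\sigma)P_i$, that is, $(n/p)\bar P_i$.
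\end{proof}

\begin{corollary}\label{cor:core}
There is a product $m_0>1$ of $t-1$ Kolyvagin primes such that $\Sel_1(m_0)$ and $\Sel_2(m_0)$ are both lines. Under Assumption \ref{ass:image}, given a non-zero $v\in H^1(\Q,W)$, one can also require that $\loc_\lambda v=0$ for every $\lambda\mid m_0$.
\end{corollary}

\begin{proof}
Start from $m=1$ and add $t-1$ primes, one at a time. By Lemma \ref{lem:chebotarev}, with $u=0$ if $v$ is given, we can choose each new prime so that $\loc_\lambda$ has rank $\min(2,\dim\Sel_i^*(m))$ on $\Sel_i^*(m)$ for both $i$. The dimensions are never zero, by Proposition \ref{prop:derivative}. By Lemma \ref{lem:step}, a dimension larger than $1$ decreases at each step, and a dimension equal to $1$ stays so. By the definition of $t$, both dimensions are $1$ at the end.
\end{proof}

\section{Torsion zero-cycles}\label{sec:torsion}

In this section we combine Theorem \ref{thm:torsion} with the descent of Section \ref{sec:descent} to prove Theorems \ref{thm:A} and \ref{thm:B}.

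\subsection{Local symbols and main result}\label{sec:symbols}

Let $a\ge1$. Suppose that $\Sigma$ is non-empty, that every $r\in\Sigma$ is congruent to $1$ modulo $p^a$, and that over $\Q_r$ each $E_i$ is a Tate curve $\mathbb G_m/q_i^\Z$ with $q_i=\rho_i^{p^a}$ for some $\rho_i\in\Q_r^\times$.

The $p^a$-th power map $\mathbb G_m/\rho_i^\Z\to\mathbb G_m/q_i^\Z$ is a $\mu_{p^a}$-torsor over $E_i$. Fix an isomorphism $\mu_{p^a}\cong\Z/p^a$ over $\Q_r$. The cup product of the two torsors is then a Brauer class on $A_{\Q_r}$, and evaluating it on zero-cycles gives a homomorphism $s_r\colon T(A)\to\Z/p^a$. For a number field $F$ and $P_i\in E_i(F)$ we have
\begin{equation}\label{eq:hilbert}
s_r\bigl(\{P_1,P_2\}_{F/\Q}\bigr)=\sum_{w\mid r}(P_1,P_2)_w,
\end{equation}
where $(\ ,\ )_w$ is the Hilbert symbol of order $p^a$, written additively, and $E_i(F_w)/p^a$ is identified with $F_w^\times/p^a$. Let $s_\Sigma=(s_r)_{r\in\Sigma}$.

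\begin{theorem}\label{thm:symbols}
Suppose that $E_1$ and $E_2$ are not isogenous over $\Qbar$ and that Assumption \ref{ass:residual} holds. Then the cokernel of $s_\Sigma\colon T(A)_{\mathrm{tors}}\to(\Z/p^a)^\Sigma$ is cyclic.
\end{theorem}

Curves with a prime of multiplicative reduction have no complex multiplication, so Assumption \ref{ass:curves} holds. We apply Section \ref{sec:descent} with $n=p^2$. The primes of $\Sigma$ are inert in $K$, hence they split completely in $H$. Therefore the direct sum over $\Sigma$ of the local conditions for $M_i$ is
\[
Y_i=\bigoplus_{r\in\Sigma}E_i(K_r)\otimes\F.
\]
We write $\loc_\Sigma$ for the localization with values in $Y_i$.

Fix $(\beta_r)\in\F_p^\Sigma$ such that $\sum_r\beta_rs_r$, taken modulo $p$, vanishes on $T(A)_{\mathrm{tors}}$. Consider the $\F$-bilinear form
\[
\beta=\sum_{r\in\Sigma}\beta_r(\ ,\ )_{K_r}\colon Y_1\times Y_2\longrightarrow\F,
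\]
where the symbols are taken modulo $p$. The Hilbert symbol is non-degenerate on the plane $K_r^\times/p$, so the rank of $\beta$ is twice the number of $r$ with $\beta_r\ne0$. Our aim is to bound this rank.

\subsection{From derivative classes to zero-cycles}

\begin{lemma}\label{lem:orthogonal}
Let $m\in\calN$, $m>1$, be such that each $\Sel_i(m)$ is a line, with generator $\kappa_i$. Then $\beta(\loc_\Sigma\kappa_1,\loc_\Sigma\kappa_2)=0$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:derivative}. For each $r\in\Sigma$, fix a $K$-embedding of $L$ in $K_r$. This extends $\loc_\Sigma$ to a map $\Lambda_i(L)\to Y_i$, and the primes of $L$ above $r$ are indexed by $\Gal(L/K)=\Delta\times\calG$. By Theorem \ref{thm:torsion} and \eqref{eq:hilbert}, we have
\[
\sum_{h\in\Delta\times\calG}\beta(\loc_\Sigma hQ_1,\loc_\Sigma hQ_2)=0
\]
for all $Q_i\in\calH_i(L)$, and by linearity for all $Q_i\in\Lambda_i(L)$. In the latter case the summand is invariant under $\Delta$, because $\eta_1\eta_2=1$. As $|\Delta|$ is prime to $p$, the sum over $\calG$ alone vanishes.

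Define $\calG$-equivariant maps
\[
\theta_i\colon\Lambda_i(L)\to Y_i\otimes_\F\F[\calG],\qquad\theta_i(Q)=\sum_{h\in\calG}\loc_\Sigma(hQ)\otimes h^{-1}.
\]
Extend $\beta$ to an $\F[\calG]$-bilinear form, and let $\#$ be the involution of $\F[\calG]$ that inverts the elements of $\calG$. The coefficient of $h'\in\calG$ in $\beta(\theta_1(Q_1),\theta_2(Q_2)^\#)$ is the above sum over $\calG$ for the pair $(Q_1,h'Q_2)$. Hence
\begin{equation}\label{eq:product}
\beta\bigl(\theta_1(Q_1),\theta_2(Q_2)^\#\bigr)=0.
\end{equation}

Write $X=\sigma-1$, so that $\F[\calG]=\F[X]/(X^d)$ and $\sum_{h\in\calG}h=X^{d-1}$. Let $P_i$ be as in Proposition \ref{prop:derivative}. Its properties (i) and (ii) give $X^e\theta_i(P_i)=0$ and $X^{e-1}\theta_i(P_i)=\loc_\Sigma\kappa_i\otimes X^{d-1}$. Therefore
\[
\theta_i(P_i)\equiv\loc_\Sigma\kappa_i\otimes X^{d-e}\pmod{X^{d-e+1}}.
\]
We have $X^\#\equiv-X\bmod X^2$, and $2(d-e)=2d/p^2<d$. So the coefficient of $X^{2(d-e)}$ in \eqref{eq:product}, for $Q_i=P_i$, is $\pm\beta(\loc_\Sigma\kappa_1,\loc_\Sigma\kappa_2)$, and it must vanish.
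\end{proof}

Let $m_0$ be as in Corollary \ref{cor:core}, and let $\kappa_i$ be a generator of $\Sel_i(m_0)$.

\begin{lemma}\label{lem:prescribe}
Let $u_i\in Y_i$. There is a Kolyvagin prime $\ell\nmid m_0$ such that, for both $i$, the group $\Sel_i(m_0\ell)$ is a line with a generator $\kappa_i'$ satisfying $\loc_\Sigma\kappa_i'\in u_i+\F\cdot\loc_\Sigma\kappa_i$.
\end{lemma}

\begin{proof}
Let $\mathcal S_i$ be the group obtained from $\Sel_i^*(m_0)$ by relaxing the conditions at $\Sigma$. Local duality gives a linear form $\nu_i(s)=\sum_{r\in\Sigma}\langle u_{i,r},\loc_rs\rangle$ on $\mathcal S_i$, which vanishes on $\tau\kappa_i$. Choose another linear form $\nu_i'$ with $\nu_i'(\tau\kappa_i)=1$, and a basis $\epsilon_i,\epsilon_i'$ of $M_i^*$. By Lemma \ref{lem:chebotarev} there is $\ell$ such that
\[
s(\Fr_\lambda)=\nu_i(s)\epsilon_i+\nu_i'(s)\epsilon_i'\qquad\text{for all }s\in\mathcal S_i.
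\]
The quotient of $H^1(K_\lambda,M_i)$ by its unramified subspace is dual to the unramified subspace of $H^1(K_\lambda,M_i^*)$, which we identify with $M_i^*$ by evaluation at $\Fr_\lambda$. Let $\zeta_i$ be the element of this quotient that pairs to $-1$ with $\epsilon_i$ and to $0$ with $\epsilon_i'$. The pair $(u_i,\zeta_i)$ is orthogonal to $\mathcal S_i$. By global duality, it is the localization of a class $\kappa_i''$ that satisfies the conditions of $\Sel_i(m_0)$ away from $\lambda$.

By Lemma \ref{lem:step} (ii), the classes $\kappa_i$ and $\kappa_i''$ form a basis of the group relaxed at $\lambda$. By the same lemma and Proposition \ref{prop:derivative}, the group $\Sel_i(m_0\ell)$ is a line in this plane, different from $\F\kappa_i$. It is thus generated by an element of $\kappa_i''+\F\kappa_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symbols}]
Write $k_i=\loc_\Sigma\kappa_i$. By Lemma \ref{lem:orthogonal} we have $\beta(k_1,k_2)=0$. Let $u_i\in Y_i$ satisfy $\beta(u_1,k_2)=\beta(k_1,u_2)=0$. By Lemmas \ref{lem:prescribe} and \ref{lem:orthogonal}, there are $c_1,c_2\in\F$ such that
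\[
0=\beta(u_1+c_1k_1,u_2+c_2k_2)=\beta(u_1,u_2).
\]
So $\beta$ vanishes on a product of two subspaces of codimension at most $1$, and its rank is at most $2$. This means that at most one $\beta_r$ is non-zero.

We have shown that every vector in the annihilator of $s_\Sigma(T(A)_{\mathrm{tors}})$ in $\F_p^\Sigma$ has at most one non-zero coordinate. A subspace with this property has dimension at most $1$. Hence the cokernel of $s_\Sigma$ is cyclic.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:groups}
Let $F$ be a number field and let $\Gamma$ be a finite abelian group. There are elliptic curves $E_1,E_2$ over $\Q$ such that $\Gamma$ embeds in $T(A_F)$ and in $\CH_0(X_F)$, where $X$ is the Kummer surface of $A=E_1\times E_2$.
\end{corollary}

\begin{proof}
We use repeatedly that a quotient of a finite abelian group is isomorphic to one of its subgroups. Choose $h$ and $k$ with $\Gamma\subseteq(\Z/h)^k$, and set $h'=2[F:\Q]h$. Let $\Sigma$ be a set of primes congruent to $1$ modulo $h'$, of even cardinality larger than $k$, and let $r_0\notin\Sigma$ be one more prime.

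Consider pairs of curves $E_i\colon y^2=x^3+a_ix+b_i$. For $r\in\Sigma$, we ask that both be Tate curves over $\Q_r$ whose parameters are $h'$-th powers. At $r_0$, we ask that $j(E_2)$ be integral and that $j(E_1)$ be not. These are non-empty open conditions on the coefficients. For the generic pair, the Galois image on $E_1[p]\times E_2[p]$ contains $\SL_2(\F_p)\times\SL_2(\F_p)$. By Hilbert's irreducibility theorem with weak approximation \cite{ekedahl}, there is a pair over $\Q$ that satisfies the local conditions and keeps this property for every $p\mid h'$. The condition at $r_0$ rules out an isogeny over $\Qbar$.

Theorem \ref{thm:symbols} now applies to every prime power $p^a$ exactly dividing $h'$. A subgroup of $(\Z/p^a)^\Sigma$ with cyclic quotient surjects onto $(\Z/p^a)^k$. So a finite subgroup of $T(A)$ surjects onto $(\Z/p^a)^k$, and letting $p$ vary we find a copy of $(\Z/h')^k$ in $T(A)$.

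The kernel of $T(A)\to T(A_F)$ is killed by $[F:\Q]$. The blow-up of $A$ along $A[2]$ has the same group $\CH_0$ as $A$ and is a double cover of $X$. Push-forward followed by pull-back along this cover is $1+[-1]_*$. This is multiplication by $2$ on the Albanese kernel, which is generated by push-forwards of symbols. Hence the kernel of $T(A)\to T(A_F)\to\CH_0(X_F)$ is killed by $2[F:\Q]$. It follows that the images of $(\Z/h')^k$ in $T(A_F)$ and in $\CH_0(X_F)$ both surject onto $(\Z/h)^k$, and therefore contain $\Gamma$.
\end{proof}

\begin{remark}
All the K3 surfaces of Corollary \ref{cor:groups} have the same geometric N\'eron--Severi lattice, of rank $18$. So the torsion of $\CH_0$ is unbounded even within a single family of lattice polarized K3 surfaces over $\Q$.
\end{remark}

\section{One-cycles on the integral model}\label{sec:one-cycles}

In this section we prove Theorem \ref{thm:C}. We work under Assumption \ref{ass:image}, which implies Assumptions \ref{ass:curves} and \ref{ass:residual}, and we take $\Sigma$ to be empty.

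\subsection{The cycle map and main result}

For a number field $F$, let $\calU_F=\operatorname{Spec}\calO_F[1/S]$, and write $\calU=\calU_\Q$. Let $\calA/\calU$ be the abelian scheme extending $A$. Set
\[
\T=T_pE_1\otimes T_pE_2,\qquad\T_n=\T/n\T,\qquad\T_n^*=\Hom(\T_n,\mu_n).
\]
The zero sections of the two curves split the K\"unneth decomposition, and exhibit $H^2(\calU,\T)$ as a direct summand of $H^4(\calA,\Zp(2))$. Projecting the cycle class gives a map
\[
\cl\colon\CH_1(\calA)\otimes\Zp\longrightarrow H^2(\calU,\T).
\]
For $P_i\in E_i(F)$, the four points that define $\{P_1,P_2\}$ extend to $\calU_F$. Pushing them forward gives a one-cycle $[P_1,P_2]_F$ on $\calA$, with generic fibre $\{P_1,P_2\}_{F/\Q}$. Its class lies in the above summand and, up to a fixed sign, it is
\begin{equation}\label{eq:cup}
\cl[P_1,P_2]_F=\Tr_{\calU_F/\calU}(\delta P_1\cup\delta P_2),
\end{equation}
where $\delta$ is the Kummer map and $\Tr$ is the trace along a finite flat morphism. For $M=\T$ or $\T_n$, let $\sha^2(M)$ be the kernel of $H^2(\calU,M)\to\bigoplus_{r\in S}H^2(\Q_r,M)$.

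\begin{theorem}\label{thm:tate}
The group $\sha^2(\T)$ is contained in the $\Zp$-span $\mathcal Z$ of the classes $\cl[P_1,P_2]_F$, where $F/K$ is finite abelian and $P_i\in\calH_i(F)$. In particular, it lies in the image of $\cl$.
\end{theorem}

We detect classes by Artin--Verdier duality \cite[Sections II.2--3]{milne}, which gives a perfect pairing
\[
\langle\ ,\ \rangle\colon H^2(\calU,\T_n)\times H^1_c(\calU,\T_n^*)\longrightarrow H^3_c(\calU,\mu_n)=\Z/n.
\]
The annihilator of $\sha^2(\T_n)$ is the image of $\bigoplus_{r\in S}H^0(\Q_r,\T_n^*)$, that is, the kernel of the map $H^1_c(\calU,\T_n^*)\to H^1(\calU,\T_n^*)$.

\subsection{The class of a derivative cycle}

Let $m\in\calN$ with $m>1$, and let $L/L'$ be the extension of degree $n$ of Section \ref{sec:derivative}. Let $\sigma'=\sigma^{d/n}$, which generates its Galois group. Kolyvagin's derivative operator $D=\sum_{k=1}^{n-1}k\sigma'^k$ satisfies $(\sigma'-1)D=n-\Tr_{L/L'}$.

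Let $P_2\in E_2(L)$ have trace zero to $L'$, so that $(\sigma'-1)DP_2=nP_2$. Let $\xi$ be the cocycle of $\Gal(L/L')$ with $\xi(\sigma')=P_2$, and choose $Q'\in E_2(\Qbar)$ with $nQ'=DP_2$. Then $h\mapsto(h-1)Q'-\xi(h)$ defines a class
\[
\kappa(P_2)\in H^1(L',E_2[n]).
\]
It is unramified outside $S$ and $m$, and its restriction to $L$ is $\delta(DP_2)$. At a prime $w$ above $m$, its value on an element of inertia lifting $\sigma'$ is $-\bar P_2$.

\begin{proposition}\label{prop:formula}
Let $P_i\in E_i(L)$ have trace zero to $L'$. Let $\tilde v\in H^1_c(\calU,\T_n^*)$, with image $v$ in $H^1(\calU,\T_n^*)$. Then
\[
\bigl\langle\cl[P_1,DP_2]_L,\tilde v\bigr\rangle=\pm\sum_{w\mid m}B_w(P_1,P_2),\qquad B_w(P_1,P_2):=\inv_w\bigl(\bar P_1\cup\kappa(P_2)\cup v\bigr),
\]
where $w$ runs over the primes of $L'$ above $m$ and $\bar P_1$ is seen in $H^0(L'_w,E_1[n])$. In particular, the class of $[P_1,DP_2]_L$ modulo $n$ lies in $\sha^2(\T_n)$.
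\end{proposition}

\begin{proof}
For $F=L$ or $L'$, let $\jmath\colon\calU_F^\circ\to\calU_F$ be the complement of the primes above $m$. For a locally constant sheaf $M$ there is a long exact sequence
\[
\cdots\to\bigoplus_{w\mid m}H^{k-1}(F_w,M)\xrightarrow{\ \partial\ }H^k(\calU_F,\jmath_!M)\to H^k(\calU_F^\circ,M)\to\cdots,
\]
and $H^1(\calU_F,\jmath_!M)$ classifies the $M$-torsors on $\calU_F^\circ$ equipped with a point over each $F_w$. Cup product with the cohomology of $\calU_F^\circ$ acts on this sequence.

By Lemma \ref{lem:reduction}, there are points $R_w\in E_1(L_w)$ with $nR_w=P_1$. The torsor $[n]^{-1}(P_1)$, together with these points, defines a lift $\tilde\delta\in H^1(\calU_L,\jmath_!E_1[n])$ of $\delta P_1$. On $\calU_L^\circ$, the class $\delta(DP_2)$ is the pull-back of $\kappa(P_2)$. Therefore $\tilde\delta\cup\kappa(P_2)\in H^2(\calU_L,\jmath_!\T_n)$ lifts $\delta P_1\cup\delta(DP_2)$. The cover $\calU_L^\circ\to\calU_{L'}^\circ$ is \'etale, and by the projection formula the trace of this lift is $\Tr(\tilde\delta)\cup\kappa(P_2)$.

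The class $\Tr(\tilde\delta)$ is given by the torsor $[n]^{-1}(\Tr_{L/L'}P_1)=E_1[n]$, together with the points $\Tr_{L_w/L'_w}R_w$. By total ramification, such a point reduces to $n\bar R_w=\bar P_1$. Hence $\Tr(\tilde\delta)=\pm\partial((\bar P_1)_w)$, and
\[
\Tr(\tilde\delta)\cup\kappa(P_2)\cup\tilde v=\pm\partial\bigl((\bar P_1\cup\kappa(P_2)\cup v)_w\bigr)\quad\text{in }H^3_c(\calU_{L'}^\circ,\mu_n).
\]
Under the identification of this group with $\Z/n$, the map $\partial$ is the sum of the local invariants. By \eqref{eq:cup} and the compatibility of duality with traces, the left-hand side is the pairing that we want to compute. The last claim follows because the formula gives zero whenever $v=0$.
\end{proof}

At a prime $w\mid m$ the modules $E_i[n]$ and $\mu_n$ are trivial, and $v$ is unramified. By the description of local duality for tamely ramified classes, there is an identification $\mu_n\cong\Z/n$, depending on $w$, under which
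\begin{equation}\label{eq:local-term}
B_w(P_1,P_2)=v(\Fr_w)(\bar P_1\otimes\bar P_2).
\end{equation}

\subsection{From derivative classes to one-cycles}

\begin{proof}[Proof of Theorem \ref{thm:tate}]
Fix $n=p^b$ with $b\ge2$, and apply Section \ref{sec:descent} with this $n$. Let $\mathcal Z_n\subseteq\sha^2(\T_n)$ be the subgroup generated by the classes of Proposition \ref{prop:formula}, for all $m>1$ in $\calN$ and all $P_i\in\calH_i(L)$ of trace zero. We show that $\mathcal Z_n=\sha^2(\T_n)$.

If not, there is $\tilde v$ orthogonal to $\mathcal Z_n$ whose image $v$ is non-zero. Multiplying by a power of $p$, we may assume that $v$ has order $p$. Identify $\T_n^*[p]$ with $W$, by means of the isomorphisms $E_i[n]/p\cong E_i[p]$ given by multiplication by $n/p$. All simple subquotients of $\T_n^*$ are isomorphic to $W$, which has no invariants. So $v$ comes from a non-zero class in $H^1(\calU,W)$, still denoted by $v$. For every $m$ we then have
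\begin{equation}\label{eq:sum}
\sum_{w\mid m}B_w(P_1,P_2)=0
\end{equation}
for all Heegner points of trace zero. The forms $B_w$ are killed by $p$. They extend $\calO$-bilinearly to $\F$-valued forms on $\Lambda_1^\circ\times\Lambda_2^\circ$, where \eqref{eq:sum} still holds.

Let $m_0$ be given by Corollary \ref{cor:core} for this $v$, and let $\kappa_i$ generate $\Sel_i(m_0)$. Since $p$ is odd and $\tau$ has trace zero on $W$, there is a non-zero $u\in W^+$. Choose $\epsilon_i\in E_i[p]$ with $u(\epsilon_1\otimes\epsilon_2)\ne0$. By Lemma \ref{lem:chebotarev}, there is a Kolyvagin prime $\ell\nmid m_0$ such that
\[
v(\Fr_\lambda)=u\qquad\text{and}\qquad(\tau\kappa_i)(\Fr_\lambda)=\epsilon_i\otimes1.
\]
Put $m=m_0\ell$. By Lemma \ref{lem:step} (ii) and Proposition \ref{prop:derivative}, the group $\Sel_i(m)$ is a line whose generator $\kappa_i'$ is ramified at $\lambda$. Consider the prime of $\Qbar$ to which $\Fr_\lambda$ is attached. Let $w_0$ be the prime of $L'$ below it, and let $\iota$ be an element of its inertia group lifting $\sigma$. The local pairings of $\kappa_i'$ with $\tau\kappa_i$ vanish away from $\lambda$, hence also at $\lambda$ by reciprocity. So $\kappa_i'(\iota)$ is orthogonal to $\epsilon_i$ under the Weil pairing, and it is a non-zero multiple of $\epsilon_i\otimes1$.

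Let $P_i\in\Lambda_i^\circ$ be attached to $\kappa_i'$ by Proposition \ref{prop:derivative}. The terms of \eqref{eq:sum} with $w\mid m_0$ vanish, because $v$ is trivial there. The primes above $\ell$ are permuted simply transitively by $\Delta$. Their terms are all equal, since $\Delta$ commutes with $\sigma$, the class $v$ comes from $\Q$, and $\eta_1\eta_2=1$. By \eqref{eq:local-term} and Proposition \ref{prop:derivative} (iii), the sum is therefore
\[
|\Delta|\cdot B_{w_0}(P_1,P_2)=|\Delta|\cdot u\bigl(\kappa_1'(\iota)\otimes\kappa_2'(\iota)\bigr)\ne0.
\]
This contradicts \eqref{eq:sum}, and proves that $\mathcal Z_n=\sha^2(\T_n)$.

Finally, $H^2(\calU,\T)/n$ injects in $H^2(\calU,\T_n)$. Hence $\sha^2(\T)\subseteq\mathcal Z+nH^2(\calU,\T)$ for every $n$. Since $H^2(\calU,\T)$ is finitely generated over $\Zp$, its submodule $\mathcal Z$ is closed, and the theorem follows.
\end{proof}

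\subsection{Applications}

At a prime where the reductions of $E_1$ and $E_2$ are isogenous, the graphs of the isogenies are vertical one-cycles on $\calA$. Let $\mathcal Z_{\mathrm{vert}}\subseteq\sha^2(\T)$ be the $\Zp$-span of the classes of all vertical one-cycles. For a self-product such graphs exist at every good prime, and they are the basis of Flach's method \cite{flach}. For non-isogenous curves they exist only at a set of primes of density zero. The next result accounts for the remaining classes.

\begin{corollary}
Under Assumption \ref{ass:image}, the group $\sha^2(\T)/\mathcal Z_{\mathrm{vert}}$ is finite and isomorphic to a subgroup of $T(A)$.
\end{corollary}

\begin{proof}
The map $\CH_1(\calA)\to\CH_0(A)$ is surjective, and its kernel is generated by vertical cycles. So $\cl$ induces a map $\CH_0(A)\to H^2(\calU,\T)/\mathcal Z_{\mathrm{vert}}$. The module $\mathcal Z$ is spanned by finitely many classes $\cl[P_1,P_2]_F$, and by Theorem \ref{thm:torsion} the corresponding zero-cycles generate a finite subgroup of $T(A)$. By Theorem \ref{thm:tate}, the image of this finite group contains $\sha^2(\T)/\mathcal Z_{\mathrm{vert}}$.
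\end{proof}

\appendix

\section{The vanishing of a theta lift}\label{app:theta}

In this appendix we prove the statement on Siegel modular forms used for Theorem \ref{thm:torsion}. It is a version for $\Sp_4$ of the parity condition in Roberts' multiplicity formula for endoscopic packets \cite{roberts}. We keep the notation of Section \ref{sec:special} and use the following known results.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Let $\Pi$ be an irreducible cuspidal automorphic representation of $\Sp_4$ over $\Q$ whose partial standard $L$-function has a pole at $s=1$. Then $\Pi$ has a non-zero theta lift to the orthogonal group of some quadratic space over $\Q$ of dimension $4$ and square discriminant (Kudla--Rallis \cite[Theorem 7.2.5]{kudla-rallis}).
\item\label{T2} Over a completion of $\Q$, an irreducible representation of $\Sp_4$ cannot be a quotient of the Weil representations of two non-isometric quadratic spaces of dimension $4$ and square discriminant. Indeed, by the conservation relations of Sun--Zhu \cite{sun-zhu}, its first occurrences in the two Witt towers have dimensions adding up to at least $12$.
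\item\label{T3} The irreducible representation of $\Sp_4(\R)$ generated by a holomorphic vector of scalar weight $2$ is a quotient of the Weil representation of a definite space of dimension $4$ (Kashiwara--Vergne \cite{kashiwara-vergne}).
\end{enumerate}

\begin{proposition}\label{prop:theta}
Let $\varphi\mapsto\Theta_\varphi$ be an $\Sp_4(\Af)$-equivariant linear map from the Schwartz space of $V(\Af)^2$ to the space of holomorphic Siegel modular forms of genus $2$, weight $2$ and arbitrary level. Suppose that, for every $\varphi$ and almost every $\ell$, the spherical Hecke algebra at $\ell$ acts on $\Theta_\varphi$ with parameter \eqref{eq:satake}. Then $\Theta_\varphi=0$ for every $\varphi$.
\end{proposition}

\begin{proof}
We first show that every $\Theta_\varphi$ is cuspidal. Otherwise, its constant term along the Klingen parabolic is non-zero. Since the weight is $2$, the factor $\mathrm{GL}_1$ of the Levi subgroup acts on this constant term through characters $\omega|\cdot|^2$ with $\omega$ of finite order. Here $|\cdot|^2$ is the square root of the modulus character. For one such $\omega$ and almost all $\ell$, the parameter \eqref{eq:satake} thus has the form $\{1,\omega(\ell)^{\pm1},\gamma_\ell^{\pm1}\}$. Let $k$ be the conductor of $\omega$. For almost all $\ell\equiv1\bmod k$ we get $\alpha_{1,\ell}=\alpha_{2,\ell}^{\pm1}$, that is, $a_\ell(E_1)=a_\ell(E_2)$. By the theorems of Chebotarev and Faltings, the two curves are isogenous over $\Q(\mu_k)$. This contradicts Assumption \ref{ass:curves}.

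Suppose now that $\Theta$ is not zero. The space of cusp forms is semisimple. So there is an irreducible cuspidal representation $\Pi$ with parameters \eqref{eq:satake}, such that $\Pi_\infty$ is as in \ref{T3} and $\Pi_\ell$ is a quotient of the Weil representation of $V_\ell$ for every prime $\ell$. The partial standard $L$-function of $\Pi$ is the product of a partial zeta function and the partial Rankin--Selberg $L$-function of the two newforms, in the unitary normalization. The latter does not vanish at $s=1$ \cite{shahidi}, so the product has a pole there.

By \ref{T1}, there is a quadratic space $V'$ over $\Q$, of dimension $4$ and square discriminant, to which $\Pi$ lifts. After replacing $V'$ by its negative if necessary, every local component of $\Pi$ is a quotient of the local Weil representation of $V'$. The space $V'$ is a multiple of the norm form of a quaternion algebra $B'$. By \ref{T2}, the algebras $B'$ and $B$ are isomorphic at every finite place. By \ref{T2} and \ref{T3}, the algebra $B'$ is definite. But $B$ is indefinite, and two quaternion algebras over $\Q$ cannot differ at exactly one place.
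\end{proof}

\end{document}
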